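\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\{\ell>0\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Lip}{\mathop{\rm Lip}\nolimits}
\newcommand{\lip}{\mathop{\rm lip}}
\newcommand{\spt}{\mathop{\rm spt}}

\begin{document}

\title{Displacement convexity of entropy splits nonsmooth spacetimes
which contain a timelike line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A globally hyperbolic spacetime which satisfies the strong energy condition
and contains a complete timelike line is a product. We extend this theorem to
nonsmooth spacetimes, where the energy condition means displacement convexity
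of Boltzmann's entropy. An infinitesimally Minkowskian $wTCD^e_q(0,N)$ space
containing a timelike line is shown to be the Lorentzian product of $\R$ with
an $RCD(0,N-1)$ space if and only if the Doppler shifts between its freely
falling clocks are locally bounded. This first-order regularity hypothesis
holds for every Lipschitz Lorentzian metric, and for warped products over
arbitrary proper geodesic spaces. An example shows that it cannot be omitted.
Neither a manifold structure nor non-branching of geodesics is assumed. The
heat flow and Bochner inequality, on which Gigli's Riemannian theorem rests,
are replaced by a single penalized transportation problem.
\end{abstract}

\tableofcontents

\section{Introduction}

Gravity pulls but does not push. The geometric form of this observation is
the strong energy condition, which asks the Ricci curvature to be non-negative
in timelike directions. It causes freely falling observers to focus, so a
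worldline which maximizes proper time for a while ought eventually to lose
this property, or else to end in a singularity. The splitting theorem of
Eschenburg, Galloway and Newman \cite{Eschenburg,Galloway,Newman} identifies
the only exception. If one worldline in a globally hyperbolic spacetime
maximizes proper time from the infinite past to the infinite future, then
nothing ever happens: spacetime is the product of a time axis with a
Riemannian manifold of non-negative Ricci curvature.

McCann \cite{McCann} and Mondino and Suhr \cite{MS} characterized the strong
energy condition by convexity of entropy along geodesics of probability
measures. The aim announced in \cite{McCann} was to carry the condition,
together with its consequences, to spacetimes which are not smooth. Cavalletti
and Mondino \cite{CM} built such a theory, and proved comparison and
singularity theorems in it. The splitting theorem has been missing. In
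positive signature, Gigli's extension \cite{Gigli} of the Cheeger--Gromoll
theorem \cite{CG} is the starting point for the structure theory of spaces
with lower Ricci bounds \cite{MN}. A Lorentzian counterpart is the declared
goal of the calculus developed in \cite{Octet}, and is posed as an open
problem in \cite[\S 9]{Quintet2}.

Here we prove such a theorem under one local regularity hypothesis on the time
separation. The hypothesis is necessary for the conclusion, and does not follow
from the other assumptions.

\subsection{Entropy, slopes and clocks in nonsmooth spacetimes}

By a {\em spacetime} $(M,\ell,m)$ we mean a connected, globally hyperbolic
Lorentzian length space in the sense of Kunzinger and S\"amann \cite{KS}, whose
underlying metric is proper, together with a Radon measure $m$ of full support.
The time separation $\ell$ is set to $-\infty$ on pairs which are not causally
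related. Thus $x\le y$ means $\ell(x,y)\ge0$ and $x\ll y$ means $\ell(x,y)>0$;
the corresponding futures and pasts are denoted by $J^\pm$ and $I^\pm$. We use
the following standard properties \cite{KS,CM}.
\begin{itemize}
\item $\ell(x,z)\ge\ell(x,y)+\ell(y,z)$, the function $\ell_+:=\max\{\ell,0\}$
is finite and continuous, and $\le$ is a closed partial order.
\item $J^+(X)\cap J^-(Y)$ is compact whenever $X$ and $Y$ are.
\item Causally related points are joined by a continuous causal curve along
which $\ell$ is additive.
\item Each $x$ lies in the closures of both $I^+(x)$ and $I^-(x)$.
\end{itemize}
It follows that the {\em diamonds} $I^+(a)\cap I^-(c)$ form a base for the
topology, and that $J^\pm(x)$ is the closure of $I^\pm(x)$.

A {\em geodesic} of length $\lambda=\lambda(\gamma)>0$ is a map
$\gamma:[0,1]\to M$ with $\ell(\gamma_s,\gamma_t)=(t-s)\lambda$ for $s\le t$. A
{\em line} is a map $\Upsilon:\R\to M$ with $\ell(\Upsilon_s,\Upsilon_t)=t-s$
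for $s\le t$. A {\em plan} $\Pi$ is a probability measure on paths, and $\mu_s$
denotes the law of $\gamma_s$ under $\Pi$. Fix $0<q<1$. A plan is {\em optimal}
if it is carried by geodesics and the law of $(\gamma_0,\gamma_1)$ maximizes
$\int\ell^q$ among causal couplings of $\mu_0$ and $\mu_1$. The entropy is
$E(\rho m):=\int\rho\log\rho\,dm$, with $E:=+\infty$ on measures which are not
absolutely continuous.

\begin{definition}[Entropic strong energy condition \cite{McCann,CM,Braun}]
A spacetime satisfies $wTCD^e_q(0,N)$ if each strongly timelike
$q$-dualizable pair $(\mu_0,\mu_1)$ of compactly supported probability measures
with finite entropy is joined by an optimal plan satisfying
\begin{equation}\label{TCD}
e^{-E(\mu_s)/N}\ge(1-s)e^{-E(\mu_0)/N}+se^{-E(\mu_1)/N}
\qquad(0\le s\le1).
\end{equation}
\end{definition}

Strong timelike dualizability means that optimal couplings exist, and are
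exactly the couplings carried by some $\ell^q$-cyclically monotone subset of
$\pl$. It holds whenever $\spt\mu_0\times\spt\mu_1\subset\pl$. The condition
above is implied by $TCD^e_q(0,N)$.

Finsler spacetimes may satisfy \eqref{TCD} without being products. They are
excluded by a parallelogram law, which we recall from \cite{Octet}. A function
or path is {\em causal} if it is order preserving. A {\em test plan} is a plan
on left-continuous causal paths with $\mu_s\le Cm$ for all $s$ and some $C$.
Such a path has a speed
$|\dot\gamma_s|=\lim_{h\downarrow0}\ell(\gamma_s,\gamma_{s+h})/h$ for a.e.\ $s$,
and $\ell(\gamma_s,\gamma_t)\ge\int_s^t|\dot\gamma|$. The {\em maximal weak
subslope} $|df|$ of a Borel causal function $f:M\to\R$ is the $m$-a.e.\ largest
function $G\ge0$ such that, for every test plan $\Pi$,
\begin{equation}\label{subslope}
(f\circ\gamma)'(s)\ge G(\gamma_s)|\dot\gamma_s|
\qquad\mbox{for $\Pi\otimes ds$-a.e. }(\gamma,s).
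\end{equation}
The spacetime is {\em infinitesimally Minkowskian} if all such functions obey
\begin{equation}\label{parallelogram}
|d(2f+g)|^2+|dg|^2=2|d(f+g)|^2+2|df|^2\qquad m\mbox{-a.e.}
\end{equation}

Our remaining hypothesis concerns $\ell$ alone. A {\em clock} is one of the
causal functions $\ell(a,\cdot)$ on $I^+(a)$, or $-\ell(\cdot,c)$ on $I^-(c)$.
It displays the proper time of observers falling freely from $a$, or
towards~$c$.

\begin{definition}[Finite Doppler shifts]\label{D:Doppler}
A spacetime has {\em finite Doppler shifts} if for each triple
$\bar a\ll z\ll\bar c$ there is a constant $C$ such that
$$
C^{-1}[\ell(x,c)-\ell(y,c)]\le\ell(a,y)-\ell(a,x)\le C[\ell(x,c)-\ell(y,c)]
$$
for all $a$ near $\bar a$, all $c$ near $\bar c$, and all $x\le y$ near $z$.
\end{definition}

In a smooth spacetime, the ratio of the increments of two clocks along a short
light ray is the ratio of the frequencies which the two observers assign to it.
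This explains the name.

\subsection{Main results and discussion}

\begin{theorem}[Nonsmooth Lorentzian splitting]\label{T:main}
Fix $0<q<1$ and $2\le N<\infty$. Let $(M,\ell,m)$ be an infinitesimally
Minkowskian spacetime which satisfies $wTCD^e_q(0,N)$ and contains a line
$\Upsilon$. The following are equivalent.

(a) The spacetime has finite Doppler shifts.

(b) There are an $RCD(0,N-1)$ space $(S,d,m_S)$, possibly a single point, and a
homeomorphism identifying $M$ with $\R\times S$, under which
$\Upsilon_t=(t,x_0)$ for some $x_0\in S$, $m=dt\otimes m_S$, and
\begin{equation}\label{product}
\ell((s,x),(t,y))=\begin{cases}
\sqrt{(t-s)^2-d(x,y)^2}&\mbox{if }t-s\ge d(x,y),\\
-\infty&\mbox{otherwise.}\end{cases}
\end{equation}
\end{theorem}

The substance is that (a) implies (b). Condition (a) is local, and mentions
neither the line, the measure nor the curvature. Appendix~\ref{S:examples}
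verifies it for warped products over arbitrary proper geodesic spaces, and for
all Lipschitz metric tensors. Since the latter are infinitesimally Minkowskian
by a theorem of Ryborz \cite{Ryborz}, we obtain:

\begin{corollary}[Splitting for Lipschitz metrics]
Let $g$ be a locally Lipschitz, globally hyperbolic Lorentzian metric on a
connected manifold $M$. If $(M,\ell_g,{\rm vol}_g)$ satisfies $wTCD^e_q(0,N)$
and contains a line, then it splits as in Theorem~\ref{T:main}(b).
\end{corollary}

Gigli's theorem needs no counterpart of (a), because distance functions are
automatically Lipschitz. Its literal translation to spacetimes is false:

\begin{proposition}[The parallelogram law is not enough]\label{P:counter}
There is a translation invariant spacetime on $\R^2$ which is infinitesimally
Minkowskian, satisfies $wTCD^e_q(0,2)$ for every $0<q<1$ and contains a line,
but is not of the form \eqref{product}.
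\end{proposition}

In this example some maximizing curves have both timelike and null parts. We do
not know whether (a) can be replaced by the absence of such curves, or by
timelike non-branching. Nor do we claim that (a) is inherited by limits of
spacetimes.

The main obstacle to proving Theorem~\ref{T:main} is the following. Once the
Busemann function $b$ of the line is known to be harmonic, its gradient flow
$F_t$ should preserve $m$. To show it preserves distances, Gigli uses the heat
flow and Bochner's inequality. Neither is known to be available in our setting.
Instead, given a test function $f\ge0$, we minimize
\begin{equation}\label{penalized}
\frac12\int(\rho_0-f)^2dm+\frac12\int\rho_1^2\,dm+\frac1\eps\int c\,d\pi
\end{equation}
over measures $\pi\ge0$ on $M^2$ with marginals $\rho_0m$ and $\rho_1m$. Here
$c\ge0$ is the cost $-\ell^q/q$, renormalized to vanish along the flow. As
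$\eps\to0$ the marginals tend to $f/2$ and $f\circ F_{-t}/2$. The optimality
conditions tie them to the Kantorovich potentials. As a result, the initial and
final slopes of the entropy become the same negative multiple of the Dirichlet
energies of these two functions. Convexity orders the slopes, so the flow
cannot increase energy. The argument uses first derivatives only, and needs no
prior regularity of the flow.

\subsection{Further related works}

The concavity of the Hamiltonian used below was found in \cite{McCann,MS}. It
makes the $p$-d'Alembertian elliptic, a fact which Braun, Gigli, McCann, Ohanyan
and S\"amann exploited to reprove the smooth splitting theorem \cite{Quintet1}
and extend it to $C^1$ metrics and weights \cite{Quintet2}. To our knowledge
this is the lowest regularity previously reached under a Ricci bound. Without a
manifold, splitting was known under the stronger hypothesis of non-negative
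timelike sectional curvature, by Beran, Ohanyan, Rott and Solis \cite{BORS}. An
almost-splitting theorem under sectional bounds appears in \cite{Almost}, where
its Gromov--Hausdorff analog under Ricci bounds is shown to fail. Synthetic
Ricci bounds for rough metrics, including impulsive gravitational waves, are
studied in \cite{BS,MRS}.

We follow the outline of Gigli's proof: harmonicity, preservation of measure,
preservation of energy, and isometry. The comparison of horizontal and vertical
derivatives in Lemma~\ref{L:velocity}, the passage from slopes to steepness in
Corollary~\ref{C:along}, and the weak d'Alembert comparison are versions of
results in \cite{Octet}, themselves modelled on \cite{AGS,Gigli}. We prove the
forms we need. Regularity of Busemann functions near a line goes back to
\cite{Eschenburg,GH}, and the derivation of Sobolev inequalities by
transportation is as in \cite{CNV}. Problem \eqref{penalized} is of
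entropy-transport type \cite{LMS}; its use here resembles the doubling of
variables for viscosity solutions. We localize the resulting energy inequality
by a variant of Le Jan's domination argument \cite{LeJan}. The relation between
curvature bounds for a warped product and its fibre is studied in \cite{CKS}.

\subsection{Plan of the paper}

Section~\ref{S:calculus} constructs a Lorentzian cometric from the subslope,
and \S\ref{S:entropy} uses it to differentiate the entropy. In
\S\ref{S:Busemann} we show the two Busemann functions agree near the line. Their
flow is shown to preserve volume in \S\ref{S:volume} and time separation in
\S\ref{S:isometry}. Section~\ref{S:product} establishes \eqref{product}, first
locally and then globally, and \S\ref{S:factor} identifies the spatial factor.
The examples, the implication (b)$\Rightarrow$(a) and
Proposition~\ref{P:counter} are deferred to Appendix~\ref{S:examples}.

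\section{Clocks and first-order calculus}\label{S:calculus}

Until the appendix, $(M,\ell,m)$ is infinitesimally Minkowskian, satisfies
$wTCD^e_q(0,N)$ and has finite Doppler shifts. Each statement has a
time-reversed version with the same proof, which we use freely.

\begin{lemma}[No null shortcuts]\label{L:regular}
(i) If $a\ll x\le y$ and $\ell(a,x)=\ell(a,y)$, then $x=y$.

(ii) Given $a\ll z$ and a neighbourhood $K$ of $z$, there are a neighbourhood
$U$ of $z$ and $\delta>0$ such that $K$ contains every $y\in J^+(U)$ with
$\ell(a,y)\le\ell(a,z)+\delta$.

(iii) The geodesics whose endpoints lie in a given compact subset of $\pl$ are
continuous, and form a compact set for uniform convergence.
\end{lemma}

\begin{proof}
(i) The clock $\ell(a,\cdot)$ is constant on a causal curve from $x$ to $y$.
For $c\gg x$, Definition~\ref{D:Doppler} shows the continuous function
$\ell_+(\cdot,c)$ is locally constant along this curve wherever it is positive.
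It is therefore constant, so $y\ll c$. Letting $c\to x$ gives $y\le x$.

(ii) We may take $K$ compact. If the claim fails, causal curves which start at
points tending to $z$ meet $\partial K$ at points accumulating at some
$z'\ge z$ with $\ell(a,z')\le\ell(a,z)$. This contradicts (i).

(iii) These geodesics lie in a compact set. A failure of equicontinuity would
produce limit points $a\le x\le y\le c$ with $x\ne y$, $\ell(a,x)=\ell(a,y)$ and
$\ell(x,c)=\ell(y,c)$, one of these values being positive. This contradicts (i)
or its time reversal.
\end{proof}

By (i), maximizing curves between chronologically related points have no null
segments, and can be parameterized as geodesics. Thus $M$ is regular in the
sense of \cite{KS}, with diamonds as localizing neighbourhoods. This permits us
to use Braun's Lorentzian version of a theorem of Rajala \cite{Rajala}. Part (i)
is \cite[Theorem 1.2]{Braun}. Part (ii) is proved in \cite[\S4]{Braun} under
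the timelike measure contraction property, which follows from $wTCD^e_q(0,N)$
by \cite{CM}.

\begin{theorem}[Interpolants with bounded density \cite{Braun}]\label{T:good}
Let $\mu_0=\rho_0m$ and $\mu_1$ be compactly supported probability measures
with bounded densities.

(i) If $\spt\mu_0\times\spt\mu_1\subset\pl$, they are joined by an optimal test
plan satisfying \eqref{TCD}.

(ii) If $\spt\mu_0\subset I^-(c)$, there is a plan on geodesics from $\mu_0$ to
$\delta_c$ with $\mu_s\le(1-s)^{-N}\|\rho_0\|_\infty m$ for $s<1$.
\end{theorem}

All our plans on geodesics will be carried by compact families as in
Lemma~\ref{L:regular}(iii). If such a $\Pi$ is a test plan and $f$ is a bounded
Borel function, then approximating $f$ in $L^1_{loc}(m)$ by continuous functions
shows
\begin{equation}\label{continuity}
s\mapsto f(\gamma_s)\quad\mbox{is continuous from $[0,1]$ into }L^1(\Pi).
\end{equation}

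\begin{definition}[Lipschitz and clocklike functions]
Let $\Omega\subset M$ be open. A continuous function $f$ belongs to
$\Lip(\Omega)$ if near each point of $\Omega$ there are a clock $\theta$ and
constant $C$ such that
$$
|f(y)-f(x)|\le C(\theta(y)-\theta(x))\qquad\mbox{whenever }x\le y.
$$
It is {\em clocklike} if also $f(y)-f(x)\ge(\theta(y)-\theta(x))/C$. A family
is {\em uniformly} clocklike if the neighbourhoods, clocks and constants can be
chosen the same for all its members. We call $f$ {\em steep} if
$f(y)-f(x)\ge\ell(x,y)$ whenever $x\le y$.
\end{definition}

We record some consequences of Definition~\ref{D:Doppler}. The choice of
$\theta$ is immaterial, and clocks based in a compact subset of $I^\pm(z)$ are
uniformly clocklike near $z$. A continuous infimum of uniformly clocklike
functions is clocklike with the same constants. The class $\Lip(\Omega)$ is
stable under composition with locally Lipschitz maps $\R^k\to\R$. It contains
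$(\ell_+(a,\cdot)-r)_+(\ell_+(\cdot,c)-r)_+$ for $r>0$, so its compactly
supported members $\Lip_c(\Omega)$ provide partitions of unity and are dense in
$C_c(\Omega)$. Finally, $f\in\Lip(\Omega)$ is uniformly Lipschitz along any
compact family of geodesics in $\Omega$, by comparison with the clocks
$\ell(\gamma_0,\cdot)$ and $-\ell(\cdot,\gamma_1)$.

\begin{proposition}[The cometric]\label{P:cometric}
There is a symmetric bilinear map
$(f,g)\in\Lip(\Omega)^2\mapsto\ip{df}{dg}\in L^\infty_{loc}(\Omega)$, compatible
with restriction to open subsets, such that:

(i) $\ip{df}{dg}=0$ a.e.\ on each level set of $f$;

(ii) $\ip{d\Phi(f_1,\dots,f_k)}{dg}=\sum_i\partial_i\Phi\,\ip{df_i}{dg}$ for
$\Phi\in C^1$;

(iii) if $f$ is locally causal, $|df|:=\ip{df}{df}^{1/2}$ is the largest
function satisfying \eqref{subslope} at those times when $\gamma_s\in\Omega$;

(iv) at a.e.\ point, the differentials of finitely many functions can be
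realized as vectors in a Minkowski space of signature $(+,-,\dots,-)$, so that
causal functions have future-directed differentials. If $f$ is clocklike with
constant $C$ relative to $\theta$, then $|df|\ge|d\theta|/C\ge1/C$ and
$\ip{df}{d\theta}\le C|d\theta|^2$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the cone of causal functions in $\Lip(M)$. From
\eqref{subslope}, the subslope is positively homogeneous and superadditive on
$\mathcal C$. It is also local: $|df|=|dg|$ a.e.\ where $f-g$ takes a given
value, since $f\circ\gamma$ and $g\circ\gamma$ have the same derivative at a.e.\
such time. To see it is locally bounded, contract the uniform measure on a small
compact neighbourhood $K$ to a future point by Theorem~\ref{T:good}(ii), and
stop at $s=1/2$. As $f$ is uniformly Lipschitz along these geodesics,
$|df|(\gamma_s)\le C$ for a.e.\ $(\gamma,s)$. Then $|df|\le C$ a.e.\ on $K$ by
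\eqref{continuity}.

For $f_1,f_2,f_3\in\mathcal C$, at a.e.\ point \eqref{parallelogram} shows
$|d(\sum a_if_i)|^2$ to be a polynomial of degree at most two in each of the
rationals $a_i\ge0$ separately. It is therefore a polynomial, and by homogeneity
a quadratic form. Hence
$\ip{df}{dg}:=\frac12(|d(f+g)|^2-|df|^2-|dg|^2)$ is additive in each argument.
Being non-negative, it is positively bilinear, and extends to
$\mathcal C-\mathcal C$. Locality gives (i).

Next, a causal $f\in\Lip(U)$ agrees near any given $z\in U$ with an element of
$\mathcal C$. Indeed, we may assume $|f|\le1$. Choose $a\ll z\ll c$ with
$J^+(a)\cap J^-(c)\subset U$, and $0<3r<\min\{\ell(a,z),\ell(z,c)\}$. Set
$$
P:=\max\{\ell(a,\cdot)/r,\tfrac12\}-2,\qquad
Q:=2-\max\{\ell(\cdot,c)/r,\tfrac12\}.
$$
The function $\max\{\min\{f,P\},Q\}$ equals $f$ near $z$. It equals
$\max\{P,Q\}$ where $\ell(a,\cdot)<r$ and $Q$ where $\ell(\cdot,c)<r$, and these
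formulas extend it to $M$. The extension is locally causal, hence monotone along
causal curves, hence in $\mathcal C$. Writing $f=(f+C\theta)-C\theta$ locally
now defines the pairing on $\Lip(\Omega)$, and (iii) follows.

If $f$ and $g$ have constants $C_f$ and $C_g$ relative to $\theta$ on some open
set, then $\ip{d(C_f\theta\pm f)}{d(C_g\theta\pm g)}\ge0$ there for all choices
of sign. Thus $|\ip{df}{dg}|\le C_fC_g|d\theta|^2$. This proves (ii), because
near each point $\Phi(f_1,\dots,f_k)$ differs from a linear combination of the
$f_i$ by a function with arbitrarily small constant.

Expanding $|d(\theta+\eps f)|+|d(\theta-\eps f)|\le2|d\theta|$ to second order
gives $|d\theta|^2\ip{df}{df}\le\ip{d\theta}{df}^2$. Also $|d\theta|\ge1$, since
clocks are steep. Applying this to rational combinations shows the Gram matrix
of a finite list containing $\theta$ has exactly one positive eigenvalue. The
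quotient by its kernel is the Minkowski space in (iv). The remaining bounds hold
since $f-\theta/C$ and $C\theta-f$ are causal.
\end{proof}

Let $p:=q/(q-1)<0$, and set $H(\xi):=|\xi|^p/p$ for future timelike $\xi$. Then
$DH(\xi)=|\xi|^{p-2}\xi$ and
\begin{equation}\label{Hessian}
D^2H(\xi)=-|\xi|^{p-2}(\cdot,\cdot)_\xi,\qquad
(\eta,\eta')_\xi:=(2-p)\frac{\ip\xi\eta\ip\xi{\eta'}}{|\xi|^2}-\ip\eta{\eta'}.
\end{equation}
The form $(\cdot,\cdot)_\xi$ is positive definite; denote its norm by
$\|\cdot\|_\xi$. By (iv), the norms $\|\cdot\|_{du}$ given by a uniformly
clocklike family of functions $u$ are uniformly equivalent over compact sets. We
omit the subscript when this choice only affects constants. We shall also use
the reverse Young inequality
\begin{equation}\label{Young}
r\lambda\ge r^p/p+\lambda^q/q\qquad(r,\lambda>0),
\end{equation}
in which equality holds precisely when $r=\lambda^{q-1}$.

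\section{The first variation of entropy}\label{S:entropy}

Let $X$ and $Y$ be compact with $X\times Y\subset\pl$. Each $\psi\in C(Y)$
defines a {\em potential}
\begin{equation}\label{potential}
\phi(x):=\min_{y\in Y}\big[\psi(y)-\ell(x,y)^q/q\big]
\end{equation}
near $X$. These functions are uniformly clocklike, with constants independent of
$\psi$. Call a coupling on $X\times Y$ {\em calibrated} if it is carried by pairs
$(x,y)$ attaining this minimum. By Kantorovich duality for continuous costs
\cite{Villani}, each optimal coupling is calibrated by some potential. If one
coupling of two measures is calibrated by $\phi$, then so is every optimal one.

\begin{lemma}[Initial velocities]\label{L:velocity}
Let $\Pi$ be a test plan on a compact family of geodesics, and let $\phi$ be
clocklike near $\spt\mu_0$. Suppose $\Pi$-a.e.\ $\gamma$ satisfies
\begin{equation}\label{gradient plan}
|d\phi|(\gamma_0)\ge\lambda^{q-1},\qquad
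\limsup_{s\downarrow0}\frac{\phi(\gamma_s)-\phi(\gamma_0)}s\le\lambda^q.
\end{equation}
Then $|d\phi|(\gamma_0)=\lambda^{q-1}$ a.e., and each $f$ of class $\Lip$ near
$\spt\mu_0$ satisfies
$$
\frac{f(\gamma_s)-f(\gamma_0)}s\ \longrightarrow\ \ip{DH(d\phi)}{df}(\gamma_0)
\qquad\mbox{weakly-$*$ in $L^\infty(\Pi)$ as }s\downarrow0.
$$
Moreover, \eqref{gradient plan} holds if $\phi$ is a potential which calibrates
the endpoints of $\Pi$.
\end{lemma}

\begin{proof}
For small $\eps$ of either sign, $v:=\phi+\eps f$ is clocklike near
$\spt\mu_0$. By \eqref{subslope}, \eqref{Young} and \eqref{continuity},
$$
\liminf_{s\downarrow0}\int\frac{v(\gamma_s)-v(\gamma_0)}s\,d\Pi
\ge\int\big[H(dv)(\gamma_0)+\lambda^q/q\big]d\Pi.
$$
On the other hand, \eqref{gradient plan} gives
$H(d\phi)(\gamma_0)\ge\lambda^q/p$ and
$$
\limsup_{s\downarrow0}\int\frac{\phi(\gamma_s)-\phi(\gamma_0)}s\,d\Pi
\le\int\lambda^q\,d\Pi\le\int\big[H(d\phi)(\gamma_0)+\lambda^q/q\big]d\Pi.
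$$
The case $\eps=0$ forces $|d\phi|(\gamma_0)=\lambda^{q-1}$. Subtracting the two
estimates, dividing by $\eps$ and letting $\eps\to0^\pm$ yields convergence of
the integrals of the difference quotients of $f$. These quotients are bounded,
and the same argument applies to the restriction of $\Pi$ to any Borel set.
Weak-$*$ convergence follows.

For a calibrating potential, the choice $y=\gamma_1$ in \eqref{potential} gives
$\phi(\gamma_s)-\phi(\gamma_0)\le\lambda^q(1-(1-s)^q)/q$. If $y$ attains the
minimum at $x$ and $x'\le x$ is nearby, then
$$
\phi(x)-\phi(x')\ge\big[(\ell(x',x)+\ell(x,y))^q-\ell(x,y)^q\big]/q.
$$
So the maximum of $\ell(x,y)^{q-1}$ over such $y$, which is upper semicontinuous
in $x$, satisfies \eqref{subslope}. This proves \eqref{gradient plan}.
\end{proof}

Given a clocklike $u$ with $|du|=1$, we write $f_\parallel:=\ip{du}{df}$ and
$f_\perp:=(f_\parallel^2-\ip{df}{df})^{1/2}$. Thus
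$\|df\|_{du}^2=(1-p)f_\parallel^2+f_\perp^2$.

\begin{corollary}[Derivatives along optimal plans]\label{C:along}
Let $u$ be clocklike on a diamond $D$ with $|du|=1$, and let $f\in\Lip(D)$.

(i) If $\Pi$ is an optimal test plan on a compact family of geodesics in $D$,
and $w:=(u\circ\gamma)'$, then for a.e.\ $(\gamma,s)$
$$
|(f\circ\gamma)'-f_\parallel w|\le f_\perp\sqrt{w^2-\lambda^2}
\qquad\mbox{and}\qquad|(f\circ\gamma)'|\le\|df\|_{du}\,\omega,
$$
where $\omega:=\big(\frac{w^2}{1-p}+w^2-\lambda^2\big)^{1/2}$ is bounded.

(ii) If $f_\parallel\ge(k^2+f_\perp^2)^{1/2}$ a.e.\ for a constant $k\ge0$, then
$f(y)-f(x)\ge k\ell(x,y)$ for all $x\le y$ in $D$.
\end{corollary}

\begin{proof}
(i) Fix $s<1$. The restriction of $\Pi$ to $[s,1]$ is optimal, by the reverse
triangle inequality for measures \cite{McCann,CM}. Split it into finitely many
pieces, each having its endpoints in a compact rectangle within $\pl$. Each piece
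is optimal, hence calibrated. By Lemma~\ref{L:velocity}, the right difference
quotients of $f\circ\gamma$ and $u\circ\gamma$ at $s$ converge weakly to
$\ip W{df}$ and $\ip W{du}$, where $W=DH(d\phi)/(1-s)$ has $|W|=\lambda$. For
a.e.\ $s$ they also converge $\Pi$-a.e. Decomposing $W$ along $du$ and its
orthogonal complement gives the first estimate. The second follows from the
Cauchy--Schwarz inequality.

(ii) By (i), $(f\circ\gamma)'\ge k\lambda$. For $x\ll y$, integrate this along
plans from Theorem~\ref{T:good}(i) whose endpoints concentrate at $x$ and $y$.
The case $x\le y$ follows by continuity.
\end{proof}

\begin{proposition}[Slope of the entropy]\label{P:slope}
Let $\mu_0=\rho_0m$ and $\mu_1=\rho_1m$ be probability measures on $X$ and $Y$
with bounded densities, admitting a coupling calibrated by \eqref{potential}. If
$\rho_0\in\Lip_c(M)$, then
\begin{equation}\label{slope}
\int\ip{DH(d\phi)}{d\rho_0}\,dm\le N\big(1-e^{(E(\mu_0)-E(\mu_1))/N}\big)
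\le E(\mu_1)-E(\mu_0).
\end{equation}
If $\rho_1\in\Lip_c(M)$ and $\psi=\max_{x\in X}[\phi(x)+\ell(x,\cdot)^q/q]$ near
$Y$, then
\begin{equation}\label{slope reversed}
E(\mu_1)-E(\mu_0)\le\int\ip{DH(d\psi)}{d\rho_1}\,dm.
\end{equation}
\end{proposition}

\begin{proof}
Take $\Pi$ from Theorem~\ref{T:good}(i); it is calibrated by $\phi$. Its
marginals $\mu_s=\rho_sm$ are carried by $K:=J^+(X)\cap J^-(Y)$. Fix $\eps>0$
and set $L_s:=\log(\rho_0+\eps s)$. From $r\log(r/r')\ge r-r'$ we get
$E(\mu_s)\ge\int L_s\,d\mu_s-\eps s\,m(K)$, while $E(\mu_0)\le\int L_s\,d\mu_0$.
Hence
$$
\frac{E(\mu_s)-E(\mu_0)}s\ge\int\frac{L_s(\gamma_s)-L_s(\gamma_0)}s\,d\Pi
-\eps\,m(K).
$$
Since $|\rho_0(\gamma_s)-\rho_0(\gamma_0)|\le Cs$, we have
$\rho_0(\gamma_0)\le(1+C/\eps)(\rho_0(\gamma_s)+\eps s)$. The integrand is
therefore bounded in absolute value by $C_\eps/\rho_0(\gamma_0)$, which belongs
to $L^1(\Pi)$. Its difference from
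$(\rho_0(\gamma_s)-\rho_0(\gamma_0))/(s\rho_0(\gamma_0))$ tends to zero
$\Pi$-a.e. By dominated convergence, Lemma~\ref{L:velocity} and
Proposition~\ref{P:cometric}(i), the integral tends to the left side of
\eqref{slope}. Now use \eqref{TCD} and let $\eps\to0$. Time reversal gives
\eqref{slope reversed}.
\end{proof}

\begin{corollary}[Faber--Krahn inequality]\label{C:FK}
Each point has a neighbourhood $U$ and a constant $C$ such that all
$f\in\Lip_c(U)$ with $m\{f\ne0\}\le1/C$ satisfy
$\int f^2dm\le C\,m\{f\ne0\}^{2/N}\int\|df\|^2dm$.
\end{corollary}

\begin{proof}
Fix a small $U$, put $X=\overline U$, and fix $Y$ and $\mu_1$ as above.
Normalize $\int f^2dm=1$ and take $\rho_0=f^2$. Jensen's inequality,
\eqref{slope} and the uniform bounds on potentials yield
$$
m\{f\ne0\}^{-1/N}\le e^{E(\mu_0)/N}\le C+C\int\|d\rho_0\|\,dm
\le C+2C\Big(\int\|df\|^2dm\Big)^{1/2}.
$$
The constant term is absorbed when $m\{f\ne0\}$ is small.
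\end{proof}

\section{A maximum principle for Busemann functions}\label{S:Busemann}

Fix the line $\Upsilon$, and let $I:=I^+(\Upsilon)\cap I^-(\Upsilon)$. As
$r\to\infty$, the clocks
$$
b^+_r:=r-\ell(\cdot,\Upsilon_r)\qquad\mbox{and}\qquad
b^-_r:=\ell(\Upsilon_{-r},\cdot)-r
$$
respectively decrease and increase on $I$ to the {\em Busemann functions}
$b^+$ and $b^-$. The reverse triangle inequality shows that both are finite and
steep, that $b^-\le b^+$, and that $b^\pm(\Upsilon_t)=t$.

Call a geodesic in $I$ a {\em flow segment} if $b^+$ and $b^-$ agree on it and
grow at unit rate with proper time. Let $Z$ be the union of all flow segments,
endpoints included, and write $b:=b^\pm$ on $Z$.

\begin{lemma}[Asymptotes near $Z$]\label{L:asymptotes}
Each $z\in Z$ has a precompact open neighbourhood $U$ on which $b^\pm$ are
clocklike, and a number $\delta>0$ with the following properties.

(i) From each point of $U$ issues a geodesic in $I$ of length $\delta$ along
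which $b^+$ grows at unit rate. Some measure on such geodesics has marginals
$\mu_0=m|_U$ and $\mu_s\le m$. The time-reversed statements hold for $b^-$.

(ii) $|db^\pm|=1$ a.e.\ on $U$, and each $0\le\rho\in\Lip_c(U)$ satisfies
\begin{equation}\label{comparison}
\int\ip{db^+}{d\rho}\,dm\le0\le\int\ip{db^-}{d\rho}\,dm.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may assume a flow segment runs from some $a\ll z$ to $z$. Then
$b^-\ge b(z)+\ell(a,\cdot)-\ell(a,z)$. Given a compact neighbourhood $K\subset I$
of $z$, Lemma~\ref{L:regular}(ii) provides $U$ and $\delta$ such that
\begin{equation}\label{confinement}
y\in J^+(U)\cap I\ \mbox{ and }\ b^-(y)\le b(z)+3\delta
\quad\Longrightarrow\quad y\in K.
\end{equation}
Since $b^+_r$ is continuous and decreases with $r$, we can shrink $U$ so that
$b^+_r\le b(z)+\delta$ on $U$ for all large $r$. On a geodesic from $x\in U$ to
$\Upsilon_r$ we have $b^-(y)\le b_r^+(y)=b^+_r(x)+\ell(x,y)$, so its first
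$2\delta$ units of proper time lie in $K$. If $U$ is small enough, they end in
the compact set $Y:=\{y\in K\mid\ell(z,y)\ge\delta\}$. Near $z$ we therefore have
$$
b^+_r(x)=\min_{y\in Y\cap I^-(\Upsilon_r)}\big[b^+_r(y)-\ell(x,y)\big].
$$
Thus the $b^+_r$ are equicontinuous and uniformly clocklike on a fixed
neighbourhood of $z$. On a smaller one they converge uniformly, and $b^+$ is
clocklike.

Repeat the construction with $K$ inside this neighbourhood. By
Lemma~\ref{L:regular}(iii), initial segments of geodesics from $x\in U$ to
$\Upsilon_r$ subconverge to geodesics along which $b^+$ grows at unit rate. Apply
Theorem~\ref{T:good}(ii) to $m|_U$ and $c=\Upsilon_r$, and restrict to the
parameter interval $[0,\delta/r]$. The lengths tend uniformly to $\delta$, and
the marginals are at most $(1-\delta/r)^{-N}m$. Any weak limit is the measure
claimed in (i).

Since $b^-\le b^+$ and $b^-$ is steep, a geodesic as in (i) is a flow segment
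whenever $b^+=b^-$ at its initial point. In particular a flow segment issues from
$z$, so the time-reversed argument also applies.

For (ii), apply Lemma~\ref{L:velocity} to the normalized measure from (i), with
$\phi=\delta^{q-1}b^+$. It gives $|db^+|=1$, and
$\int\rho\,d\mu_s\le\int\rho\,d\mu_0$ gives the first inequality. The second is
its time reversal.
\end{proof}

\begin{proposition}[Strong maximum principle]\label{P:SMP}
The set $Z$ is open. On it, $b$ is clocklike, $|db|=1$, and
\begin{equation}\label{harmonic}
\int\ip{db}{d\rho}\,dm=0\qquad\mbox{for all }\rho\in\Lip_c(Z).
\end{equation}
\end{proposition}

\begin{proof}
Let $D$ be a diamond about $z\in Z$ on which Lemma~\ref{L:asymptotes} and
Corollary~\ref{C:FK} apply. It suffices to show $e:=b^+-b^-\ge0$ vanishes near
$z$, for then the geodesics of Lemma~\ref{L:asymptotes}(i) starting there are
flow segments, and \eqref{harmonic} follows from \eqref{comparison}.

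Since $|db^+|=|db^-|$, the vector $de$ is orthogonal to $\xi:=db^++db^-$. Hence
$(de,\cdot)_\xi=-\ip{de}\cdot$, and \eqref{comparison} becomes the elliptic
inequality
\begin{equation}\label{super}
\int(de,d\rho)_\xi\,dm\ge0\qquad\mbox{for }0\le\rho\in\Lip_c(D).
\end{equation}

{\em Claim 1: If $e(x)=0$, then $\{e=0\}$ has positive measure in every
neighbourhood of $x\in D$.}

Choose $\zeta\in\Lip_c(D)$ supported in the neighbourhood, with
$0\le\zeta\le1=\zeta(x)$. For $k>0$ set $v:=k\zeta-e$ and $a(r):=m\{v>r\}$.
Testing \eqref{super} with $\rho=(v-r)_+$, $r\ge0$, gives
$\int\|d\rho\|_\xi^2\le k\int(d\zeta,d\rho)_\xi$, whence
$\int\|d\rho\|_\xi^2\le Ck^2a(r)$. If $a(0)$ is small enough for
Corollary~\ref{C:FK} to apply, then
$$
(r'-r)^2a(r')\le Ck^2a(r)^{1+2/N}\qquad(0\le r<r').
$$
The De Giorgi--Stampacchia iteration \cite[Lemme 4.1]{Stampacchia} now shows $a$
vanishes at $r=C'k\,a(0)^{1/N}$. But $a(r)>0$ for $r<k$, since $v(x)=k$. So
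$a(0)$ is bounded below independently of $k$. As
$\{v>0\}\subset\spt\zeta\cap\{e<k\}$, letting $k\to0$ proves the claim.

{\em Claim 2: If $x,y\in D$ are chronologically related in either order and
$e(x)=0$, then $e(y)=0$.}

Testing \eqref{super} with $\zeta^2/(e+k)$ gives
$\int\zeta^2\|d\log(e+k)\|_\xi^2\le4\int\|d\zeta\|_\xi^2$ for all
$\zeta\in\Lip_c(D)$. Suppose $e(y)>0$. By Claim 1 and Theorem~\ref{T:good}(i),
an optimal test plan joins a measure on $\{e=0\}$ near $x$ with a measure on
$\{e>e(y)/2\}$ near $y$. By Corollary~\ref{C:along}(i) with $u=b^+$, the mean
variation of $\log(e+k)$ along it stays bounded as $k\to0$, which is absurd.

Choose $z'\gg z$ in $D$. Two applications of Claim 2 show $e=0$ on
$D\cap I^-(z')$, a neighbourhood of $z$.
\end{proof}

\section{The Busemann flow preserves volume}\label{S:volume}

Flow segments might still branch, so we begin with the relation
$$
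R_t:=\{(x,y)\in Z^2\mid\ell(x,y)=b(y)-b(x)=t\}.
$$
Fix $z\in Z$. By \eqref{confinement} and its time reversal, both entries of a
pair in $R_t$ lie in any prescribed neighbourhood of $z$, provided $t$ is small
and one of them is close enough to $z$. Choose $U\subset Z$ and $\delta$ as in
Lemma~\ref{L:asymptotes}, so small that for $t\le\delta$ all points
$R_t$-related to $U$ lie in a compact subset of $Z$. Below, {\em near $z$} means
in a neighbourhood independent of $t$. We shall shrink this neighbourhood and
$\delta$ finitely many times, so that all compositions are defined.

Fix $0<t\le\delta$. Call a compact set $X\subset U$ {\em small} if there is a
compact $Y\subset Z$ with $X\times Y\subset\pl$, whose interior contains all $y$
with $(x,y)\in R_t$ for some $x\in X$. Since $R_t$ is closed in $Z^2$, each point
of $U$ has a small neighbourhood. On $X\times Y$ define
\begin{equation}\label{cost}
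c(x,y):=t^{q-1}(b(y)-b(x))-t^q/p-\ell(x,y)^q/q.
\end{equation}
By steepness of $b$ and \eqref{Young}, this continuous function is non-negative
and vanishes exactly on $R_t$. Thus $\psi=t^{q-1}b-t^q/p$ has potential
$\phi=t^{q-1}b$ on $X$, with $DH(d\phi)=t\,db$.

A {\em flow coupling} is a finite measure on $R_t$ whose marginals have bounded
densities. If its marginals are $\sigma m$ and $\sigma'm$, where
$\sigma\in\Lip_c(U)$ has small support, then \eqref{slope} and \eqref{harmonic}
give
\begin{equation}\label{second law}
\int\sigma'\log\sigma'\,dm\ge\int\sigma\log\sigma\,dm.
\end{equation}
Lemma~\ref{L:asymptotes}(i) provides a flow coupling $\kappa$ whose first
marginal is $m|_U$ and whose second is at most $m$.

\begin{lemma}[Flow couplings are deterministic]\label{L:deterministic}
There are a Borel set $B$ and a Borel map $F_{-t}:B\to U$ such that
$\kappa=(F_{-t}\times id)_\#(m|_B)$. Every flow coupling whose first marginal is
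carried by $U$ is absolutely continuous with respect to $\kappa$.
\end{lemma}

\begin{proof}
Disintegrate $d\kappa(x,y)=d\kappa_y(x)\,\vartheta(y)\,dm(y)$, with $\kappa_y$ a
probability measure and $\vartheta\le1$. For $\sigma\ge0$ as in
\eqref{second law}, the flow coupling $\sigma(x)\kappa$ has second density
$\vartheta\bar\sigma$, where $\bar\sigma(y)=\int\sigma\,d\kappa_y$. By Jensen's
inequality,
$$
\int\vartheta\bar\sigma\log(\vartheta\bar\sigma)\,dm
\le\int\vartheta\bar\sigma\log\bar\sigma\,dm\le\int\sigma\log\sigma\,dm.
$$
Equality holds throughout by \eqref{second law}. So for a.e.\ $y$ in
$B:=\{\vartheta>0\}$, the function $\sigma$ is $\kappa_y$-a.e.\ constant, and
$\vartheta(y)=1$ unless this constant is zero. Countably many such $\sigma$
separate the points of $U$ and have no common zero there. Hence $\vartheta=1_B$
and $\kappa_y$ is a Dirac mass, at a point we call $F(y)=F_{-t}(y)$. We extend
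functions of the form $f\circ F$ by zero outside $B$.

Let $\pi$ be a flow coupling with densities $\rho_0,\rho_1$. By restriction we
may assume $\spt\rho_0$ lies in the interior of a small set, and choose $\sigma$
positive on $\spt\rho_0$. For small $s>0$,
$s\pi+(\sigma-s\rho_0)(x)\kappa$ is a flow coupling with densities $\sigma$ and
$\sigma\circ F+s(\rho_1-\rho_0\circ F)$. Equality holds in \eqref{second law} at
$s=0$. Differentiating there, by convexity and monotone convergence, gives
$$
\int\rho_1\log(\sigma\circ F)\,dm\ge\int\rho_0\log\sigma\,dm>-\infty.
$$
In particular $\rho_1$ vanishes outside $B$. Replace $\sigma$ by $\sigma e^{rf}$
with $f\in\Lip_c(U)$, and let $r\to\pm\infty$, to find $F_\#(\rho_1m)=\rho_0m$.
Applied to the restrictions of $\pi$ to $\{x\in A\}$, for $A$ in a countable
base, this shows $F(y)=x$ for $\pi$-a.e.\ $(x,y)$. Thus $\pi=\rho_1(y)\kappa$.
\end{proof}

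Time reversal yields a flow coupling $\kappa'$ with second marginal $m|_U$,
carried by the graph of a map $y=F_t(x)$. On $U\times U$ each of $\kappa$ and
$\kappa'$ is absolutely continuous with respect to the other. We conclude:

\begin{corollary}[Volume is preserved]\label{C:volume}
Near $z$, the maps $F_t$ and $F_{-t}$ are defined a.e., are mutually inverse and
preserve $m$. A flow coupling there with first density $\rho_0$ is carried by the
graph of $F_t$, and has second density $\rho_0\circ F_{-t}$.
\end{corollary}

\section{Isometry from entropic convexity}\label{S:isometry}

So far $F_t$ is merely measurable. The next proposition is the heart of the
paper. From now on $\|\cdot\|:=\|\cdot\|_{db}$, and $f_\parallel$, $f_\perp$
refer to $u=b$.

\begin{proposition}[The flow does not increase energy]\label{P:energy}
Let $0\le f\in\Lip_c(U)$ be supported in the interior of a small set $X$ near
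$z$. There are functions $f_j\in\Lip_c(Z)$ such that $f_j\to f\circ F_{-t}$ in
$L^2(m)$ and $\|df_j\|\to G$ weakly in $L^2(m)$, where
$$
\int G^2dm\le\int\|df\|^2dm.
$$
\end{proposition}

\begin{proof}
Take $Y$ and $c$ as in \eqref{cost}. For $\eps>0$, minimize \eqref{penalized}
over measures $\pi\ge0$ on $X\times Y$ with square integrable marginal densities
$\rho_0,\rho_1$. A minimizer exists by weak compactness and lower
semicontinuity. We suppress its dependence on $\eps$.

{\em Step 1: the optimality conditions.} Set
$$
\Theta(x,y):=\rho_0(x)-f(x)+\rho_1(y)+c(x,y)/\eps.
$$
Adding to $\pi$ a small multiple of $m\otimes m$ restricted to a Borel set shows
$\Theta\ge0$ holds $m\otimes m$-a.e. Multiplying $\pi$ by densities close to $1$
shows $\Theta=0$ holds $\pi$-a.e. Define the continuous functions
$$
\beta(y):=\mathop{\rm ess\,sup}_{x\in X}\big[f(x)-\rho_0(x)-c(x,y)/\eps\big],
\qquad\alpha(x):=\min_{y\in Y}\big[\beta(y)+c(x,y)/\eps\big].
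$$
Then $\beta\le\rho_1$ and $f-\rho_0\le\alpha$ hold $m$-a.e. In particular
$\beta=\max_{x\in X}[\alpha(x)-c(x,\cdot)/\eps]$ on $Y$, and we use this formula
to extend $\beta$ near $Y$. For $\pi$-a.e.\ $(x,y)$,
$$
f(x)-\rho_0(x)\le\alpha(x)\le\beta(y)+c(x,y)/\eps
\le\rho_1(y)+c(x,y)/\eps=f(x)-\rho_0(x).
$$
So equality holds throughout, and a.e.\ on $X$ and $Y$ respectively,
\begin{equation}\label{marginals}
\rho_0=(f-\alpha)_+,\qquad\rho_1=\beta_+.
\end{equation}
Moreover $\pi$ is calibrated by the pair
$$
\phi:=t^{q-1}b+\eps\alpha,\qquad\psi:=t^{q-1}b-t^q/p+\eps\beta,
$$
which are related as in Proposition~\ref{P:slope}. They are clocklike near $X$
and $Y$, uniformly in $\eps$.

The identity $\Theta=0$ also shows $\rho_0\le f$ and $\rho_1\le\max f$, and that
$c\le\eps\max f$ on $\spt\pi$. For small $\eps$, the supports of $\rho_0$ and
$\rho_1$ are therefore interior to $X$ and $Y$. By \eqref{marginals}, both
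belong to $\Lip_c(Z)$.

{\em Step 2: the marginals converge.} The competitor $\frac12f(x)\kappa$ shows
the minimum is at most $\frac14\int f^2$. Any weak limit of $\pi$ as $\eps\to0$
is a flow coupling, so its densities have the form $\bar\rho$ and
$\bar\rho\circ F_{-t}$ by Corollary~\ref{C:volume}. Lower semicontinuity gives
$$
\frac14\int f^2\ge\frac12\int(\bar\rho-f)^2+\frac12\int\bar\rho^2
=\frac14\int f^2+\int(\bar\rho-f/2)^2.
$$
Thus $\bar\rho=f/2$ and no norm is lost in the limit. Hence
$2\rho_1\to f\circ F_{-t}$ strongly in $L^2(m)$.

{\em Step 3: comparison of slopes.} After normalizing the common mass of
$\rho_0$ and $\rho_1$, Proposition~\ref{P:slope} gives
\begin{equation}\label{ordered}
\int\ip{DH(d\phi)}{d\rho_0}\,dm\le\int\ip{DH(d\psi)}{d\rho_1}\,dm;
\end{equation}
this is trivial if the mass is zero. Put $\xi:=t^{q-1}db$. By \eqref{harmonic},
we may subtract $DH(\xi)=t\,db$ from both $DH(d\phi)$ and $DH(d\psi)$. The forms
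$$
h_0:=-|\xi|^{2-p}\int_0^1D^2H(\xi+r\eps\,d\alpha)\,dr,\qquad
h_1:=-|\xi|^{2-p}\int_0^1D^2H(\xi+r\eps\,d\beta)\,dr
$$
are symmetric and comparable to $\|\cdot\|^2$ uniformly in $\eps$, by
\eqref{Hessian} and Step 1. Using \eqref{marginals} and locality,
\eqref{ordered} becomes
\begin{equation}\label{key}
\int h_1(d\rho_1,d\rho_1)\,dm\le\int h_0(df-d\rho_0,d\rho_0)\,dm
\le\frac14\int_{\{\rho_0>0\}}h_0(df,df)\,dm,
\end{equation}
the second inequality being a completion of the square.

The middle term of \eqref{key} is non-negative, so $\|d\rho_0\|$ is bounded in
$L^2$. Then so is $\|d\rho_1\|$. Consequently $\eps\|d\alpha\|1_{\{\rho_0>0\}}$
and $\eps\|d\beta\|1_{\{\rho_1>0\}}$ tend to zero in measure. On
$\{\rho_i>0\}$, the difference between $h_i$ and $\|\cdot\|^2$ is thus bounded
and tends to zero in measure. It follows that the right side of \eqref{key} has
upper limit at most $\frac14\int\|df\|^2$, and that
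$h_1(d\rho_1,d\rho_1)^{1/2}-\|d\rho_1\|\to0$ in $L^1$. Take $f_j=2\rho_1$ along a
sequence $\eps_j\to0$ for which $\|df_j\|$ converges weakly. Weak lower
semicontinuity of the $L^2$ norm completes the proof.
\end{proof}

\begin{proposition}[The flow preserves time separation]\label{P:isometry}
Near $z$ and for small $|t|$, the maps $F_t$ have representatives which form a
jointly continuous local flow preserving $\ell$ and $m$. Its orbits are flow
segments.
\end{proposition}

\begin{proof}
Fix $t>0$ and write $F=F_{-t}$. Let $\Pi$ be an optimal test plan from
Theorem~\ref{T:good}(i), lying in a diamond near $z$. Define $w$ and $\omega$ as
in Corollary~\ref{C:along}.

{\em Step 1: a pointwise bound.} For $f$ and $f_j$ as in
Proposition~\ref{P:energy} we have
$|(f_j\circ\gamma)'|\le\|df_j\|(\gamma_s)\,\omega$. Composition with
$(\gamma,s)\mapsto\gamma_s$ is bounded from $L^2(m)$ to $L^2(\Pi\otimes ds)$, so
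we can pass to the limit. Thus $f\circ F\circ\gamma\in H^1(0,1)$ for a.e.\
$\gamma$, and its derivative $Df$ satisfies $|Df|\le G(\gamma_s)\,\omega$. By a
partition of unity, every $u\in\Lip(Z)$ has such a derivative $Du$ and a bound of
this form. Let $G_u\in L^2(m)$ be the a.e.\ least non-negative function for which
$|Du|\le G_u(\gamma_s)\,\omega$ holds a.e.

Let $\chi\ge0$ satisfy the hypotheses of Proposition~\ref{P:energy}. Apply that
proposition to the sawtooth functions
$g_k:=\chi\,{\rm dist}(u,\frac1k\mathbf Z)$. The chain and Leibniz rules give
$$
\|dg_k\|\le\chi\|du\|+\|d\chi\|/k,\qquad
|Dg_k|\ge\chi(F\gamma_s)|Du|-|D\chi|/k.
$$
The latter implies $(\chi\circ F)G_u\le G_{g_k}+G_\chi/k$. Letting $k\to\infty$
yields $\int(\chi\circ F)^2G_u^2\,dm\le\int\chi^2\|du\|^2dm$. Since $\chi$ is
arbitrary and $F$ is invertible and preserves $m$, we conclude
$G_u\le\|du\|\circ F$.

{\em Step 2: recovering the Lorentzian estimate.} We have $Db=w$, because
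$b\circ F=b-t$. Step 1 applied to $u-ab$ gives, for all rational and hence all
real $a$,
$$
|Du-aw|\le\big((1-p)(u_\parallel-a)^2+u_\perp^2\big)^{1/2}\omega,
$$
where $u_\parallel$ and $u_\perp$ are evaluated at $F\gamma_s$. Optimizing over
$a$ yields $|Du-u_\parallel w|\le u_\perp\sqrt{w^2-\lambda^2}$. For causal $u$
this implies $Du\ge|du|(F\gamma_s)\,\lambda$.

Take $u=\max\{\ell(o,\cdot),r\}$, with $o$ in a countable dense set and $r>0$
rational. Then $|du|\ge1$ on $\{u>r\}$. By \eqref{continuity}, the endpoint
values of the $H^1$ function $u\circ F\circ\gamma$ are $u(F\gamma_0)$ and
$u(F\gamma_1)$ for a.e.\ $\gamma$. Hence
$\ell(o,F\gamma_1)\ge\ell(o,F\gamma_0)+\lambda$ whenever $o\ll F\gamma_0$.
Letting $o\to F\gamma_0$,
\begin{equation}\label{expansion}
\ell(F\gamma_0,F\gamma_1)\ge\ell(\gamma_0,\gamma_1)\qquad\Pi\mbox{-a.e.}
\end{equation}

{\em Step 3: continuous representatives.} Let $(x',x)$ and $(y',y)$ be pairs in
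$\spt\kappa$ near $z$, with $x\ll y$. The points close to $x$ which $F$ sends
close to $x'$ form a set of positive measure, and likewise for $y$. Applying
\eqref{expansion} to uniform measures on these sets gives
$\ell(x',y')\ge\ell(x,y)$ in the limit. Together with its time reversal, this
shows $\ell_+(x',y')=\ell_+(x,y)$ for any two pairs in $\spt\kappa$ near $z$.

Both projections of $\spt\kappa$ cover a neighbourhood of $z$. So if $(x',x)$ and
$(x'',x)$ lie in $\spt\kappa$ near $z$, then $I^+(x')$ and $I^+(x'')$ agree in a
neighbourhood of both points, forcing $x'=x''$. The same holds for the other
entry. Near $z$, the closed set $\spt\kappa\subset R_t$ is therefore the graph of
a homeomorphism representing $F_t$. It preserves $\ell_+$, and hence also $\le$
and $\ell$.

For $s,t>0$, the map $F_s\circ F_t$ induces a flow coupling on $R_{s+t}$, so it
equals $F_{s+t}$ by Corollary~\ref{C:volume} and continuity. The orbits are thus
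flow segments. They are equicontinuous by Lemma~\ref{L:regular}(iii), which
gives joint continuity.
\end{proof}

\section{The product structure}\label{S:product}

Let $S$ be a small neighbourhood of $z$ in $\{b=b(z)\}$. The map
$(t,x)\mapsto F_t(x)$ is a homeomorphism from $(-\delta,\delta)\times S$ onto a
neighbourhood of $z$. We call it a {\em chart}, and use it to name points.

\begin{proposition}[Local splitting]\label{P:local}
After shrinking the chart, \eqref{product} holds in it for a metric $d$ which
induces the topology of $S$. Points near $z$ are joined by $d$-minimizing paths.
\end{proposition}

\begin{proof}
All points below are close enough to $z$ for the relevant causal curves and
their translates to stay in the chart. Set
$$
d(x,y):=\min\{t\ge0\mid(0,x)\le(t,y)\}.
$$
By Proposition~\ref{P:isometry}, $(s,x)\le(t,y)$ if and only if
$t-s\ge d(x,y)$. So $d$ obeys the triangle inequality. It vanishes only on the
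diagonal, by Lemma~\ref{L:regular}(i) and because $b$ is clocklike. It tends to
zero there since $\ll$ is open, and is therefore continuous. We do not yet know
it is symmetric.

Suppose $f\in\Lip$ is independent of $t$. Lemma~\ref{L:velocity}, applied to the
flow, shows $f_\parallel=0$. For constants $a\ge k\ge0$,
Proposition~\ref{P:cometric}(iii) and Corollary~\ref{C:along}(ii) now show that on
any diamond in the chart,
\begin{equation}\label{criterion}
ab+f\mbox{ has causal increments at least }k\ell
\quad\Longleftrightarrow\quad f_\perp^2\le a^2-k^2\mbox{ a.e.}
\end{equation}
The right side depends only on $a^2-k^2$, and not on the sign of $f$.

{\em Lower bound and symmetry.} Fix $x,y\in S$ and $T>d(x,y)$, and set
$v:=d(x,y)/T$. Project a causal curve from $(0,x)$ to $(d(x,y),y)$ onto $S$, and
slow it down to obtain a path $\eta:[0,T]\to S$. Both this path and its reverse
satisfy
$$
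\min\{d(\eta_s,\eta_t),d(\eta_t,\eta_s)\}\le v|t-s|.
$$
Let $\eta$ denote either of them. We claim that if $u\in\Lip$ is steep near a
point $(t_0,\eta_{t_0})$, then $u(t,\eta_t)-t\sqrt{1-v^2}$ is non-decreasing near
$t_0$.

Comparing $(t,x')$ and $(t,y')$ with $(t+d(x',y'),y')$ gives
$|u(t,x')-u(t,y')|\le Cd(x',y')$. Convolution in $t$ preserves steepness. So we
may assume $\partial_tu$ exists, is continuous, and obeys an estimate of the same
kind. Fix $t_1$ near $t_0$, and set $f:=u(t_1,\cdot)$ and
$a:=\partial_tu(t_1,\eta_{t_1})\ge1$. Then $f\in\Lip$. Given $\eps>0$, the
remainder
$$
u(t,x')-f(x')-a(t-t_1)=\int_{t_1}^t\big(\partial_tu(\tau,x')-a\big)\,d\tau
$$
has causal increments bounded in absolute value by those of $\eps b$ near
$(t_1,\eta_{t_1})$. Hence $(a+\eps)b+f$ is steep there. By \eqref{criterion},
both $Lb\pm f$ are causal there, where $L^2=(a+\eps)^2-1$. This means
$|f(x')-f(y')|\le Ld(x',y')$ near $\eta_{t_1}$. The lower right derivative of
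$u(t,\eta_t)$ at $t_1$ is therefore at least $a-v\sqrt{a^2-1}\ge\sqrt{1-v^2}$,
which proves the claim.

Apply the claim to $u=\ell(o,\cdot)$ with $o\ll(0,\eta_0)$. Along the path $u$
increases as long as it is positive, so it remains positive. Letting
$o\to(0,\eta_0)$ shows that $\ell((0,x),(T,y))$ and $\ell((0,y),(T,x))$ are both
at least $\sqrt{T^2-d(x,y)^2}$. In particular $d(y,x)\le d(x,y)$. So $d$ is a
continuous metric, which induces the topology of any precompact piece of the
slice, and $\eta$ is minimizing.

{\em Upper bound.} For $f:=d(x,\cdot)$, both $b\pm f$ are causal. Thus $f\in\Lip$,
and \eqref{criterion} shows $b\cosh r-f\sinh r$ is steep for each $r\ge0$. Hence
$\ell((0,x),(T,y))\le T\cosh r-d(x,y)\sinh r$. Minimizing over $r$ completes the
proof.
\end{proof}

\begin{proposition}[Global splitting]\label{P:global}
We have $Z=M$, and the flow is complete. It identifies $M$ with $\R\times S$,
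where now $S:=\{b=0\}$, so that \eqref{product} holds for a proper geodesic
metric $d$, and $m=dt\otimes m_S$.
\end{proposition}

\begin{proof}
In a chart every flow segment is vertical, so the local flows combine into one
local flow on $Z$. On its open domain, $F_t$ acts in charts by a time translation
and a local isometry of slices. A curve in $Z$ thus has a {\em horizontal speed},
that of its projection to the slices, which is unchanged when its points slide
continuously along flow lines. A Lipschitz curve is causal if $b$ increases along
it at least at this speed.

Suppose the flow line through $x$ is complete. Let $\eta:[0,1]\to M$ be a future-
or past-directed geodesic from $x$. By \eqref{product}, as long as $\eta$ stays in
$Z$, the function $b\circ\eta$ has constant slope $a$ and the horizontal speed is
at most $|a|$. Put $C:=2|a|$ and fix $T>C$. Consider those $s$ for which
$F_t(\eta_r)$ is defined in $Z$ whenever $r\le s$ and $|t|\le T-Cr$. They form a
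relatively open interval in $[0,1]$ containing $0$. Let $s_0$ be its supremum.

For $s<s'<s_0$ and $|t|\le T-Cs'$, the curves
$r\mapsto F_{t\mp C(s'-r)}(\eta_r)$ on $[s,s']$ are respectively future and past
causal. Therefore
\begin{equation}\label{trapped}
F_{t-C(s'-s)}(\eta_s)\le F_t(\eta_{s'})\le F_{t+C(s'-s)}(\eta_s).
\end{equation}
With $s=0$, this confines the flow segments $t\mapsto F_t(\eta_{s'})$,
$|t|\le T-Cs_0$, to the compact set $J^+(F_{-T}x)\cap J^-(F_Tx)\subset I$. As
$s'\to s_0$ they subconverge to a geodesic $\sigma$ with $\sigma_0=\eta_{s_0}$,
and $\sigma_t$ satisfies \eqref{trapped} with $s'=s_0$. Apply the causal
functions $b^\pm$ to this inequality and let $s\to s_0$, to find
$b^\pm(\sigma_t)=b(x)+as_0+t$. So $\sigma$ is a flow segment, and our interval
contains $s_0$. It is therefore all of $[0,1]$. As $T$ was arbitrary, the flow
line through $\eta_1$ is complete.

The set of points on complete flow lines thus contains $\Upsilon$, and contains
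$I^\pm(x)$ along with $x$. Both it and its complement are then open, so it equals
$M$. Hence $(t,x)\mapsto F_t(x)$ is a homeomorphism from $\R\times S$ to $M$.
Being translation invariant, $m$ is a product $dt\otimes m_S$.

On the connected space $S$, let $d$ be the infimum of horizontal lengths. It
agrees locally with the metrics of the charts. Cut a maximizing causal curve into
pieces lying in charts, and use the reverse triangle inequality of the Minkowski
plane, to get the upper bound in \eqref{product}. Lifting a path of length less
than $t-s$ at constant speed gives the lower bound; the null case follows since
$\le$ is closed. Finally, the closed ball of radius $r$ about $x$ is the compact
set $S\cap J^+(F_{-r}x)\cap J^-(F_rx)$. So the length space $(S,d)$ is proper,
hence geodesic.
\end{proof}

\section{Ricci lower bounds for the spatial factor}\label{S:factor}

Erbar, Kuwada and Sturm \cite{EKS} show a metric measure space is $RCD(0,n)$ if
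and only if its Cheeger energy is a quadratic form and it satisfies $CD^e(0,n)$.
The latter means that measures of finite entropy are joined by a $W_2$-geodesic
obeying \eqref{TCD} with $n$ in place of $N$; as usual it suffices to consider
compact supports. The next two lemmas therefore complete the proof that (a)
implies (b) in Theorem~\ref{T:main}.

\begin{lemma}[Non-relativistic limit]
$(S,d,m_S)$ satisfies $CD^e(0,N-1)$.
\end{lemma}

\begin{proof}
Let $\nu_0,\nu_1$ be compactly supported probability measures on $S$ with finite
entropy. Set $a_i:=e^{-E(\nu_i)/(N-1)}$ and $a_s:=(1-s)a_0+sa_1$. Take the
products of $\nu_0$ and $\nu_1$ with the uniform distributions on $[0,a_0]$ and
$[T,T+a_1]$. For large $T$ they are joined by an optimal plan satisfying
\eqref{TCD}. Its geodesics have affine time component, and project to constant
speed minimizing geodesics of $S$. Subtract $sT$ from the time coordinate at
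parameter $s$. This changes no entropy, and the shifted plans subconverge as
$T\to\infty$. The limit still satisfies \eqref{TCD}, by lower semicontinuity
of~$E$.

Writing the elapsed time as $T+\tau$, we have uniformly
$$
T^{2-q}\Big[\frac{((T+\tau)^2-d^2)^{q/2}-T^q}q-T^{q-1}\tau\Big]
\longrightarrow-\frac{(1-q)\tau^2+d^2}2.
$$
The mean of $\tau$ is the same for all couplings, so the limit plan minimizes the
mean of $(1-q)\tau^2+d^2$. Since its endpoint measures are products, it minimizes
each term separately. Its marginal $\mu_s$ thus projects to the uniform
distribution on $[0,a_s]$ and to a $W_2$-geodesic $\nu_s$ in $S$.
Superadditivity of entropy gives $E(\mu_s)\ge E(\nu_s)-\log a_s$, whereas
$e^{-E(\mu_i)/N}=a_i$ for $i=0,1$. Now \eqref{TCD} implies
$a_se^{-E(\nu_s)}\ge a_s^N$, or $e^{-E(\nu_s)/(N-1)}\ge a_s$, as required.
\end{proof}

\begin{lemma}[Infinitesimal Hilbertianity]
The Cheeger energy of $(S,d,m_S)$ is quadratic.
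\end{lemma}

\begin{proof}
Let $f$ be Lipschitz on $S$, with pointwise Lipschitz constant $\lip f$, and
regard it as a function on $M$. By translation invariance $f_\perp$ is a function
on $S$, and $f_\perp^2=-\ip{df}{df}$ is quadratic in $f$. For large $a$, the
functions $ab\pm f$ are causal, with subslope $(a^2-f_\perp^2)^{1/2}$. By
\eqref{product}, $(a^2-(\lip f)^2)^{1/2}$ satisfies \eqref{subslope} for them.
Hence $f_\perp\le\lip f$.

Next take a test plan on absolutely continuous curves $\eta$ in $S$, in the sense
of \cite{AGS}. For $k>1$, lift each curve to
$s\mapsto(\tau+k\int_0^s|\dot\eta|,\eta_s)$, with $\tau$ independent and uniform
in $[0,1]$. This gives a test plan on $M$, so \eqref{subslope} yields
$$
|(f\circ\eta)'|\le\Big(ak-\sqrt{a^2-f_\perp^2}\sqrt{k^2-1}\Big)|\dot\eta|.
$$
As $a=rk\to\infty$ the bracket tends to $r/2+f_\perp^2/(2r)$. Minimizing over
rational $r>0$ shows $f_\perp$ is a weak upper gradient of $f$. The minimal one
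therefore satisfies $|\nabla f|_w\le f_\perp\le\lip f$.

By Ambrosio, Gigli and Savar\'e \cite{AGS}, $\int|\nabla f|_w^2\,dm_S$ is the
lower semicontinuous relaxation in $L^2$ of $\int(\lip f)^2dm_S$. It is then also
the relaxation of the quadratic form $\int f_\perp^2\,dm_S$, and so is quadratic.
\end{proof}

\appendix

\section{Spacetimes with and without finite Doppler shifts}\label{S:examples}

\begin{lemma}[Lipschitz metrics and warped products]
The following have finite Doppler shifts:

(i) globally hyperbolic manifolds with a locally Lipschitz Lorentzian metric $g$;

(ii) warped products $dt^2-a(t)^2d^2$ of an open interval with a proper geodesic
space $(S,d)$, where $a>0$ is smooth.

In particular, (b) implies (a) in Theorem~\ref{T:main}.
\end{lemma}

\begin{proof}
(i) Lange, Lytchak and S\"amann \cite{LLS} show that geodesics are $C^{1,1}$ and
solve the geodesic equation in Filippov's sense. Thus
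$|\gamma''|\le C|\gamma'|^2$ in coordinates. Geodesics with endpoints in a
compact subset of $\pl$ have bounded length for an auxiliary Riemannian metric,
so Gronwall's inequality bounds $|\gamma'|$ and $|\gamma''|$. They are therefore
uniformly timelike.

Let $\gamma$ be such a geodesic from $a$ to $x$, and let $r:=|y-x|$ be small in a
chart. Bend a final portion of $\gamma$ of fixed size linearly, so that it ends
at $y$. It stays timelike and its length changes by $O(r)$. Hence
$\ell(a,\cdot)$ is Lipschitz. If $x\le y$, then $y-x$ lies within $o(r)$ of the
future cone of $g_x$. The straight segment from $\gamma_{1-r}$ to $y$ has
displacement $r\gamma'_1+(y-x)+O(r^2)$. Its length is thus at least
$r(\lambda+c)$, for a uniform $c>0$, and $\ell(a,y)-\ell(a,x)\ge cr$. By this and
its time reversal, all clocks have causal increments comparable to $|y-x|$,
locally uniformly in their base points.

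(ii) Here $\ell((t_0,x_0),(t,x))$ equals the time separation from $(t_0,0)$ to
$(t,d(x_0,x))$ for the smooth metric $dt^2-a(t)^2dr^2$ \cite{AGKS}. The map
$(t,x)\mapsto(t,d(x_0,x))$ preserves causal order. By (i), the causal increments
of every clock are locally comparable to those of $t$, with the required
uniformity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:counter}]
Equip $\R^2$ with Lebesgue measure. Set $\ell(v,v'):=n(v'-v)$, where
$$
n(t,x):=\min_{|r|\le1}\,(t\cosh r-x\sinh r)
$$
when this is non-negative, and $n:=-\infty$ otherwise. This function is concave
and positively homogeneous on the closed cone $t\ge|x|\tanh1$. It defines a
spacetime in which straight segments maximize, and the $t$-axis is a line.

A causal function is monotone with respect to a cone with interior, so is
differentiable a.e. Its differential has the form $k(\cosh r\,dt-\sinh r\,dx)$
with $k\ge0$ and $|r|\le1$. Since $df\ge kn$, the chain rule along test plans
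gives $|df|\ge k$. Translations in the directions $(\cosh r',\sinh r')$, for
rational $|r'|\le1$, give $|df|\le k\cosh(r-r')$. So
$|df|^2=(\partial_tf)^2-(\partial_xf)^2$, and \eqref{parallelogram} holds.

To verify \eqref{TCD} we use the argument known for normed spaces
\cite{Villani}. Let $c_j$ be a mollification of
$\sup_w[n(w)^q-j|v-w|^2]-|v|^2/j$, fine enough for the error to vanish locally
uniformly as $j\to\infty$. This function of $v$ is smooth and uniformly concave.
The map $T_j$ which maximizes $\int c_j(T(v)-v)\,d\mu_0(v)$ among those pushing
$\mu_0$ to $\mu_1$ has a.e.\ a derivative with non-negative real eigenvalues; see
e.g.~\cite{Agueh}. So $\det((1-s)I+sDT_j)^{1/2}$ is concave in $s$. The Jacobian
equation and Jensen's inequality then give \eqref{TCD} with $N=2$ for the linear
interpolation. We have $c_j\ge n^q-o(1)$ locally uniformly, and
$\limsup c_j(v_j)\le n(v)^q$ as $v_j\to v$, where $(-\infty)^q:=-\infty$. Hence
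the couplings subconverge to an $\ell^q$-optimal one. For a strongly timelike
dualizable pair it is carried by $\pl$. Its linear interpolation is an optimal
plan, which satisfies \eqref{TCD} by lower semicontinuity.

Finally, $v=(\cosh1,\sinh1)$ and $w=(\sinh1,\cosh1)$ satisfy $n(w)=0$ and
$n(v)=n(v+w)=1$. The points $0\ll v\le v+w$ violate the conclusion of
Lemma~\ref{L:regular}(i), which holds in every product \eqref{product}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agueh} M.~Agueh. Existence of solutions to degenerate parabolic
equations via the Monge--Kantorovich theory. {\em Adv. Differential Equations} 10
(2005).

\bibitem{AGKS} S.~Alexander, M.~Graf, M.~Kunzinger and C.~S\"amann. Generalized
cones as Lorentzian length spaces: causality, curvature, and singularity
theorems. {\em Comm. Anal. Geom.} 31 (2023).

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. Calculus and heat flow in
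metric measure spaces and applications to spaces with Ricci bounds from below.
{\em Invent. Math.} 195 (2014).

\bibitem{Octet} T.~Beran, M.~Braun, M.~Calisti, N.~Gigli, R.J.~McCann,
A.~Ohanyan, F.~Rott and C.~S\"amann. A nonlinear d'Alembert comparison theorem
and causal differential calculus on metric measure spacetimes. arXiv:2408.15968.

\bibitem{BORS} T.~Beran, A.~Ohanyan, F.~Rott and D.~Solis. The splitting theorem
for globally hyperbolic Lorentzian length spaces with non-negative timelike
curvature. {\em Lett. Math. Phys.} 113 (2023).

\bibitem{Braun} M.~Braun. Good geodesics satisfying the timelike
curvature-dimension condition. {\em Nonlinear Anal.} 229 (2023);
arXiv:2205.06950.

\bibitem{Quintet1} M.~Braun, N.~Gigli, R.J.~McCann, A.~Ohanyan and C.~S\"amann.
An elliptic proof of the splitting theorems from Lorentzian geometry.
arXiv:2410.12632.

\bibitem{Quintet2} M.~Braun, N.~Gigli, R.J.~McCann, A.~Ohanyan and C.~S\"amann.
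A Lorentzian splitting theorem for continuously differentiable metrics and
weights. arXiv:2507.06836.

\bibitem{BS} M.~Braun and M.~S\'alamo Candal. Comparison theory for Lipschitz
spacetimes. arXiv:2603.24195.

\bibitem{CKS} M.~Calisti, C.~Ketterer and C.~S\"amann. Generalized cones
admitting a curvature-dimension condition. Preprint, 2025.

\bibitem{CM} F.~Cavalletti and A.~Mondino. Optimal transport in Lorentzian
synthetic spaces, synthetic timelike Ricci curvature lower bounds and
applications. {\em Camb. J. Math.} 12 (2024).

\bibitem{CG} J.~Cheeger and D.~Gromoll. The splitting theorem for manifolds of
nonnegative Ricci curvature. {\em J. Differential Geom.} 6 (1971).

\bibitem{CNV} D.~Cordero-Erausquin, B.~Nazaret and C.~Villani. A
mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg
inequalities. {\em Adv. Math.} 182 (2004).

\bibitem{EKS} M.~Erbar, K.~Kuwada and K.-T.~Sturm. On the equivalence of the
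entropic curvature-dimension condition and Bochner's inequality on metric measure
spaces. {\em Invent. Math.} 201 (2015).

\bibitem{Eschenburg} J.-H.~Eschenburg. The splitting theorem for space-times with
strong energy condition. {\em J. Differential Geom.} 27 (1988).

\bibitem{Galloway} G.J.~Galloway. The Lorentzian splitting theorem without the
completeness assumption. {\em J. Differential Geom.} 29 (1989).

\bibitem{GH} G.J.~Galloway and A.~Horta. Regularity of Lorentzian Busemann
functions. {\em Trans. Amer. Math. Soc.} 348 (1996).

\bibitem{Gigli} N.~Gigli. The splitting theorem in non-smooth context.
arXiv:1302.5555.

\bibitem{Almost} N.~Gigli, M.~Graf, R.J.~McCann, A.~Ohanyan, E.~Woolgar and
M.~Zanardini. Almost-splitting of spacetimes under timelike sectional curvature
bounds. arXiv:2610.10051.

\bibitem{KS} M.~Kunzinger and C.~S\"amann. Lorentzian length spaces.
{\em Ann. Global Anal. Geom.} 54 (2018).

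\bibitem{LLS} C.~Lange, A.~Lytchak and C.~S\"amann. Lorentz meets Lipschitz.
{\em Adv. Theor. Math. Phys.} 25 (2021).

\bibitem{LeJan} Y.~Le Jan. Mesures associ\'ees \`a une forme de Dirichlet.
Applications. {\em Bull. Soc. Math. France} 106 (1978).

\bibitem{LMS} M.~Liero, A.~Mielke and G.~Savar\'e. Optimal entropy-transport
problems and a new Hellinger--Kantorovich distance between positive measures.
{\em Invent. Math.} 211 (2018).

\bibitem{McCann} R.J.~McCann. Displacement convexity of Boltzmann's entropy
characterizes the strong energy condition from general relativity.
{\em Camb. J. Math.} 8 (2020).

\bibitem{MN} A.~Mondino and A.~Naber. Structure theory of metric measure spaces
with lower Ricci curvature bounds. {\em J. Eur. Math. Soc.} 21 (2019).

\bibitem{MRS} A.~Mondino, V.~Ryborz and C.~S\"amann. Stability of synthetic
timelike Ricci bounds under $C^0$-limits and applications to impulsive
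gravitational waves. arXiv:2605.03172.

\bibitem{MS} A.~Mondino and S.~Suhr. An optimal transport formulation of the
Einstein equations of general relativity. {\em J. Eur. Math. Soc.} 25 (2023).

\bibitem{Newman} R.P.A.C.~Newman. A proof of the splitting conjecture of
S.-T.~Yau. {\em J. Differential Geom.} 31 (1990).

\bibitem{Rajala} T.~Rajala. Interpolated measures with bounded density in metric
spaces satisfying the curvature-dimension conditions of Sturm.
{\em J. Funct. Anal.} 263 (2012).

\bibitem{Ryborz} V.~Ryborz. Infinitesimal Minkowskianity for manifolds with
continuous Lorentzian metrics. arXiv:2604.22420.

\bibitem{Stampacchia} G.~Stampacchia. Le probl\`eme de Dirichlet pour les
\'equations elliptiques du second ordre \`a coefficients discontinus.
{\em Ann. Inst. Fourier} 15 (1965).

\bibitem{Villani} C.~Villani. {\em Optimal Transport: Old and New.} Springer,
2009.

\end{thebibliography}

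\end{document}
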